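# Reider-type bounds for adjoint embeddings of surfaces, and a counterexample to Mukai's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be the blow-up of $|K_S+D|^\vee$ along a surface $S$. Under Reider-type conditions on curves, Bertram, Fleck, Pan and Sullivan showed that $3H-E$ is nef on $Y$ when $D^2\ge16$, and that $2H-E$ is nef when $D^2\ge25$. We lower these bounds to $13$ and $17$, the first of which is optimal. We then show that the section ring of $2H-E$ need not be generated in degree one, however large $D^2$ is. In our examples $D=5A$ with $A$ ample, and $K_S+5A$ is not projectively normal. This disproves Mukai's conjecture on the syzygies of adjoint line bundles on surfaces.

## 1. Introduction

We work over $\mathbb C$. Let $S$ be a smooth projective surface, $D$ an ample divisor, and $L=K_S+D$. For an integer $k\ge3$, consider the condition

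$$(R_k)\qquad D\cdot G\ge G^2+k\quad\text{for every nonzero effective divisor }G\text{ with }G^2\le0.$$

If $D^2\ge10$ and $(R_3)$ holds, then $L$ embeds $S$ in $\mathbb P=|L|^\vee$ by Reider's theorem [Re]. Let $Y$ be the blow-up of $\mathbb P$ along $S$, with hyperplane class $H$ and exceptional divisor $E$.

### Previous results

Bertram, Fleck, Pan and Sullivan [BFPS, Theorem 7.1] showed that $3H-E$ is nef if $D^2\ge16$ and $(R_3)$ holds, and that $2H-E$ is nef if $D^2\ge25$ and $(R_4)$ holds. (See Remark 4.1 on the last hypothesis.) These are the best bounds I know for arbitrary surfaces. They raise the question whether the section rings of these divisors are generated in degree one. More is known on special surfaces. For instance, an abelian surface with $D^2\ge20$ satisfying $(R_4)$ is projectively normal, with ideal generated by quadrics [LSW].

The general expectation is *Mukai's conjecture* [EL]: if $A$ is ample on $S$, then $K_S+mA$ satisfies property $N_p$ for all $m\ge p+4$. Here $N_0$ means projective normality, and $N_1$ means that in addition the ideal is generated by quadrics. The conjecture was proved for very ample $A$ by Ein and Lazarsfeld [EL], and for ample and base point free $A$ by Bangere and Lacini [BL]. For arbitrary ample $A$ it has been open even for $p=0$; see [BL] and the recent account in [NW].

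### New results

**Theorem A.** *Let $k\ge3$. Assume $(R_k)$ and $D^2>\max(4k,k^2)$. Then*
$$(kH-(k-2)E)\cdot T\ge0$$
*for every irreducible curve $T\subset Y$ whose general point does not lie over the linear span of a subscheme of $S$ of length $<k/2$. For $k=3,4$ the inequality holds for all curves. Thus:*

1. *If $D^2\ge13$ and $(R_3)$ holds, then $3H-E$ is nef. The bound $13$ is optimal.*
2. *If $D^2\ge17$ and $(R_4)$ holds, then $2H-E$ is nef. This fails for $D^2=14$.*

**Theorem B.** *For every integer $\ell\ge1$ there are a genus two curve $C$, an elliptic curve $B$, and an ample line bundle $A$ on $S=C\times B$ with $A^2=2\ell$, such that the following hold for $D=5A$.*

1. *The map $\operatorname{Sym}^2H^0(K_S+5A)\to H^0(2K_S+10A)$ is not surjective.*
2. *The divisor $2H-E$ is nef and big, but $\bigoplus_{j\ge0}H^0(Y,j(2H-E))$ is not generated in degree one.*

Mukai's conjecture predicts $N_1$ for $K_S+5A$. By Theorem B even $N_0$ fails, so **the conjecture is false**. Remark 2.2 gives a counterexample of general type and one in dimension three.

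I do not decide whether $17$ can be lowered to $15$ or $16$. Nor do I decide whether $K_S+mA$ is always projectively normal for $m=4$, or for all $m$ beyond a universal bound.

Theorem A uses the families of [BFPS], the positivity lemma of Bayer and Macrì [BM], and derived duality as in [Ma]. The gain comes from combining self-duality with integrality of Chern classes.

Theorem B uses Fourier–Mukai transforms as fractional twists of line bundles, an idea from the work of Pareschi and of Jiang–Pareschi [JP]. The obstruction is a base point of a $(1,2)$-polarization $\Xi$. Such base points are also known to obstruct projective normality of $\Xi^2$, by work of Ohbuchi (see [LSW]).

## 2. The counterexample

We use the fact that a real class on an abelian surface is ample if it has positive square and positive intersection with a nef class.

### 2.1. The curve

Let $B$ and $B_1$ be elliptic curves without complex multiplication, related by an isogeny of degree $7$. Put $J=B\times B_1$. Then
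$$NS(J)=\mathbb Z\oplus\mathbb Z\oplus\operatorname{Hom}(B,B_1)=\mathbb Z^3,$$
with intersection form
$$(x,y,z)\cdot(x',y',z')=xy'+x'y-14zz'.$$
Here $f=(1,0,0)$ is the class of a fibre of $\mathrm{pr}_1:J\to B$. Set
$$\theta=(8,22,5),\qquad \zeta=(3,9,2).$$
Then
$$\theta^2=2,\quad \zeta^2=-2,\quad \theta\cdot\zeta=-2,\quad \theta\cdot f=22,\quad \zeta\cdot f=9.$$
Consequently
$$\xi:=3\theta+\zeta\ \text{ is ample with }\xi^2=4,\qquad \zeta+tf\ \text{ is ample for }t>\tfrac19. \tag{2.1}$$

The class $\theta$ is a principal polarization. Its intersection with every class is even, so it is not a product polarization. By Weil's theorem, $(J,\theta)$ is the Jacobian of a smooth curve $C$ of genus two. Fix a Weierstrass point $w$ and embed $C$ in $J$ by $x\mapsto x-w$.

### 2.2. The line bundle

Choose an integer $n$ with $n^2>2\ell$, and put $\phi=n\cdot\mathrm{pr}_1:J\to B$. Its restriction to $C$ has degree $d=22n^2$. Let $o\in B$ be the origin and $\mathcal P$ the normalized Poincaré bundle on $B\times B$. For $\eta\in\operatorname{Pic}^1(C)$, to be chosen below, define
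$$A=\big(\eta\boxtimes\mathcal O_B((d+\ell)o)\big)\otimes(\phi|_C\times1)^*\mathcal P\quad\text{on }S=C\times B.$$
Numerically, $A$ is the pullback under the finite map $\phi|_C\times1$ of
$$\tfrac1d[o\times B]+(d+\ell)[B\times o]+c_1(\mathcal P).$$
This class has square $2\ell/d$ and is ample. So $A$ is ample and $A^2=2\ell$. The same computation shows that $A-C_b$ is nef, where $C_b=C\times\{b\}$.

Put $L=K_S+5A$, let $\pi:S\to B$ be the projection, and put $\mathcal V=\pi_*L$. On each $C_b$ the bundle $L$ has degree $7$, so it is projectively normal by Castelnuovo's theorem. We obtain an exact sequence of vector bundles
$$0\to\mathcal Q\to\operatorname{Sym}^2\mathcal V\to\pi_*L^2\to0. \tag{2.2}$$
The fibre of $\mathcal Q$ at $b$ is the $8$-dimensional space of quadrics containing $C_b\subset\mathbb P^5$.

**Proposition 2.1.** *For a suitable $\eta$ there is a nonzero map $\mathcal Q\to\mathcal O_B(-o)$.*

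*Proof.* By Serre duality, we must arrange that $H^1(B,\mathcal Q(o))\neq0$.

*Step 1: transfer to the Jacobian.* The sum map $u:C^{(2)}\to J$ is the blow-up of $0$, with exceptional curve $\mathsf e=|\omega_C|$. The curve $w+C\subset C^{(2)}$ has class $u^*\theta-\mathsf e$. The diagonal $\Delta\subset C^{(2)}$ has class $4u^*\theta-6\mathsf e$, because $u_*\Delta=[2]_*\theta=4\theta$ and $\Delta\cdot\mathsf e=6$.

Let $M=\omega_C\otimes\eta^5$, and let $M^{(2)}$ be the descent of $M\boxtimes M$ to $C^{(2)}$. Then $M^{(2)}(-\Delta)$ has class
$$7(u^*\theta-\mathsf e)-(4u^*\theta-6\mathsf e)=3u^*\theta-\mathsf e.$$
Hence $M^{(2)}(-\Delta)=u^*\mathcal L(-\mathsf e)$ for a line bundle $\mathcal L$ of class $3\theta$ on $J$. Twisting $\eta$ by $\alpha|_C$, with $\alpha\in\operatorname{Pic}^0(J)$, twists $\mathcal L$ by $\alpha^5$. So every line bundle $\mathcal L$ of class $3\theta$ arises from some $\eta$.

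By biadditivity of $\mathcal P$, the bundle $L\boxtimes L$ on $S\times_BS=C\times C\times B$ is the pullback of
$$\big(M^{(2)}\boxtimes\mathcal O_B(10(d+\ell)o)\big)\otimes(5\phi u\times1)^*\mathcal P$$
from $C^{(2)}\times B$. This identification respects the exchange of factors, since both actions are trivial over the diagonal. The direct image on $B$ of the displayed bundle is therefore $\operatorname{Sym}^2\mathcal V$. The subbundle $\mathcal Q$ consists of the sections vanishing on $\Delta\times B$.

Put $\rho=10(d+\ell)+1$ and $N=\mathcal O_B(\rho o)$. Let $\mathfrak m$ be the ideal of $0\in J$. Pushing forward by $u$ gives
$$\mathcal Q(o)=\mathrm{pr}_{B*}\Big(\big((\mathfrak m\otimes\mathcal L)\boxtimes N\big)\otimes(5\phi\times1)^*\mathcal P\Big).$$
The sheaf in parentheses has no higher direct images on $B$, because every line bundle of class $3\theta$ is ample and globally generated. It has none on $J$, because $\deg N>0$. Hence
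$$H^1(B,\mathcal Q(o))=H^1(J,\mathfrak m\otimes\mathcal L\otimes U),\qquad U=(5\phi)^*\widehat N,$$
where $\widehat N=\mathrm{pr}_{1*}(\mathcal P\otimes\mathrm{pr}_2^*N)$ is a vector bundle of rank $\rho$. It thus suffices to find $\mathcal L$ such that $\mathcal L\otimes U$ is not globally generated at $0$.

*Step 2: choice of $\mathcal L$.* A line bundle of class $\xi$ has $h^0=2$ and positive self-intersection, so it has a base point. After translating, we obtain a line bundle $\Xi$ of class $\xi$ all of whose sections vanish at $0$.

Take any $\mathcal L_0$ of class $3\theta$ and put $\mathcal G=\Xi\otimes\mathcal L_0^{-1}\otimes U^\vee$. Mukai's formula [Mu, Proposition 3.11] gives $[\rho]^*\widehat N\cong(N^{-1})^{\oplus\rho}$. Therefore $[\rho]^*\mathcal G$ is a direct sum of copies of a line bundle of class
$$\rho^2\zeta+25n^2\rho f=\rho\,(\rho\zeta+25n^2f).$$
Since $n^2>2\ell$, we have
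$$\rho=220n^2+10\ell+1<225n^2.$$
So $25n^2/\rho>1/9$, and the integral class $\rho\zeta+25n^2f$ is ample by (2.1). By Lefschetz's theorem, $[\rho]^*\mathcal G$ is globally generated.

Pullback of sections gives a decomposition
$$H^0([\rho]^*\mathcal G)=\bigoplus_{\alpha\in\operatorname{Pic}^0(J)[\rho]}H^0(\mathcal G\otimes\alpha).$$
So some $\mathcal G\otimes\alpha$ has a section that does not vanish at $0$. Put $\mathcal L=\mathcal L_0\otimes\alpha^{-1}$. That section is a map $\mathcal L\otimes U\to\Xi$ which is surjective at $0$. As $\Xi$ is not globally generated at $0$, neither is $\mathcal L\otimes U$. ∎

### 2.3. Proof of Theorem B(1)

Since $\omega_B$ is trivial, on the smooth threefold $S\times_BS$ we have
$$L\boxtimes L=\omega_{S\times_BS}\otimes(A\boxtimes A)^5.$$
The bundle $A\boxtimes A$ is ample, being restricted from $S\times S$. Kodaira vanishing gives $H^1(B,\mathcal V\otimes\mathcal V)=0$, and hence $H^1(B,\operatorname{Sym}^2\mathcal V)=0$. By (2.2),
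$$\operatorname{coker}\big(H^0(B,\operatorname{Sym}^2\mathcal V)\to H^0(S,L^2)\big)=H^1(B,\mathcal Q)=\operatorname{Hom}(\mathcal Q,\mathcal O_B)^\vee.$$
This is nonzero by Proposition 2.1. The multiplication map on $\operatorname{Sym}^2H^0(L)$ factors through $H^0(B,\operatorname{Sym}^2\mathcal V)$, so it is not surjective. ∎

For $\ell=1$ and $n=2$, the example is a surface in $\mathbb P^{469}$.

**Remark 2.2.** Let $\beta:B'\to B$ be a double cover of genus two with $\omega_{B'}=\beta^*\mathcal O_B(o)$, and let $A'$ be the pullback of $A$ to $C\times B'$. The bundle of quadrics for $K+5A'$ is $\beta^*\mathcal Q\otimes\omega_{B'}^2$. It has a nonzero map to $\omega_{B'}$, so its $H^1$ is nonzero. Kodaira vanishing applies as above, since $\omega_{B'}$ is nef. Thus $K+5A'$ is not projectively normal on a product of two genus two curves.

By the Künneth formula, $K+5(A\boxtimes\mathcal O(1))$ is not projectively normal on $S\times\mathbb P^1$ either. So the higher-dimensional conjecture, with bound $m\ge\dim+2+p$, fails for $p=0$ in dimension three.

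## 3. Stability of self-dual extensions

In this section we assume $(R_k)$ and $D^2>\max(4k,k^2)$.

### 3.1. Standard facts

For $F\in D^b(S)$ of rank $r=r(F)$, and for $a\in\mathbb R$, put
$$\iota(F)=D\cdot c_1(F)+\tfrac12rD^2,\qquad P_a(F)=\operatorname{ch}_2(F)+\tfrac12D\cdot c_1(F)+ar.$$
Slope stability of sheaves refers to $D$. Let $\mathcal T$ be the extension closure of the torsion sheaves and the slope-semistable sheaves with $\iota>0$. Let $\mathcal F$ be the extension closure of the torsion-free slope-semistable sheaves with $\iota\le0$. Let $\mathcal A=\langle\mathcal F[1],\mathcal T\rangle$ be the tilted heart.

We use the following results, in which $a<D^2/8$.

**(S1)** The pair $\sigma_a=(\mathcal A,-P_a+i\,\iota)$ is a Bridgeland stability condition, with slope $P_a/\iota$. In particular, a nonzero object of $\mathcal A$ has $\iota\ge0$, and has $P_a>0$ if $\iota=0$ [MS, §6].

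**(S2)** Every $\sigma_a$-semistable object, and every torsion-free slope-semistable sheaf, satisfies $\iota^2\ge2D^2r\big(P_a+r(D^2/8-a)\big)$ [MS, §6].

**(S3)** The duality $F^\dagger=R\mathcal Hom(F,\mathcal O_S(-D))[1]$ sends $(r,\iota,P_a)$ to $(-r,\iota,-P_a)$. It preserves the class of $\sigma_a$-semistable objects of $\mathcal A$ with $\iota>0$. This is the duality theorem of [Ma], twisted by a line bundle.

**(S4)** Let $T$ be a smooth projective curve and $p:S\times T\to S$ the projection. If all fibres of $\mathcal E\in D^b(S\times T)$ are $\sigma_a$-semistable objects of $\mathcal A$ with $P_a=0$, then $P_a(Rp_*\mathcal E)\le0$ [BM, Lemma 3.3].

**(S5)** A slope-stable torsion-free sheaf satisfies $c_1^2\ge2r\operatorname{ch}_2$. If equality holds, it is a projectively flat vector bundle whose pullback to any smooth projective curve is semistable (Bogomolov, Donaldson; see [Na, IV.4.1]).

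Write $\sigma=\sigma_{k/2}$, $P=P_{k/2}$ and $\nu=P/\iota$. Then $P$ takes values in $\frac12\mathbb Z$, and (S2) reads
$$\iota^2\ge D^2\Big(2rP+\tfrac14r^2(D^2-4k)\Big). \tag{3.1}$$

A sheaf $F\in\mathcal T$ of positive rank has a slope-stable torsion-free quotient $F^{\min}$ of minimal slope. The kernel lies in $\mathcal T$, so $F^{\min}$ is also a quotient in $\mathcal A$. Below, $W$ denotes a finite subscheme of $S$, possibly empty, of length $|W|$.

### 3.2. Numerical lemmas

**Lemma 3.1.** *Let $G$ be a divisor with $0<D\cdot G<D^2/2$. If $G$ is effective, or if $D\cdot G\ge k$, then $P(I_W(-G))\le0$.*

*Proof.* We have $P(I_W(-G))=\frac12(G^2-D\cdot G+k)-|W|$. The case $G^2\le0$ follows from the hypotheses. Suppose $x=G^2\ge1$ and $D\cdot G\le x+k-1$. The Hodge index inequality $xD^2\le(D\cdot G)^2$ gives $2x<D\cdot G$, so $x<k-1$. It then gives $D^2\le(x+k-1)^2/x\le k^2$, a contradiction. ∎

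**Lemma 3.2.** *Let $F\in\mathcal T$ be a $\sigma$-semistable sheaf of rank one with $P(F)>0$ and $\iota(F)\le D^2/2$. Any nonzero map $F\to\mathcal O_S$ is an isomorphism onto an ideal $I_W$ with $|W|<k/2$.*

*Proof.* Write the image as $I_W(-G)$ with $G\ge0$. The kernel is torsion, so the image is a quotient in $\mathcal A$. It therefore has $\iota>0$ and $P>0$. Lemma 3.1 forces $G=0$, and then $|W|<k/2$. The kernel now has $\iota=0$, so it vanishes by semistability. ∎

**Lemma 3.3.** *Suppose $F$ satisfies (3.1), with $r\ge2$, $P>0$ and $0<\iota\le D^2/2$. Then $k=4$, $r=2$, $P=\frac12$, and $(D^2,\iota)$ is $(17,8)$ or $(18,9)$.*

*Proof.* Since $P\ge\frac12$, inequality (3.1) gives
$$D^2\ge4r+r^2(D^2-4k).$$
In particular $3D^2\le16k-8$. With $D^2>\max(4k,k^2)$, this leaves only $(k,D^2)=(3,13),(4,17),(4,18)$. A rank $r\ge3$ would require $D^2\ge21$, so $r=2$. Now $\iota$ is an integer, and
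$$D^2(4P+D^2-4k)\le\iota^2\le(D^2/2)^2.$$
For $D^2=13$ this would give $39\le\iota^2\le36$. For $D^2=17,18$ it gives the stated values. ∎

### 3.3. The extensions

Let $I$ be $\mathcal O_S$ or the ideal of a point, and let $j\in\{0,1\}$ be its colength. Then $\iota(I)=D^2/2$, $P(I)=k/2-j>0$, and $P_j(I)=0$.

**Lemma 3.4.** *Both $I$ and $I^\dagger$ are semistable for $\sigma$ and for $\sigma_j$.*

*Proof.* By (S3) it suffices to treat $I$. Its nonzero subobjects in $\mathcal A$ are sheaves of positive rank.

Suppose the first Harder–Narasimhan factor $F$ for $\sigma$ has $\nu(F)>\nu(I)$. Then $\iota(F)<D^2/2$, by (S1) applied to $I/F$. Lemma 3.2 excludes rank one. Lemma 3.3 then gives $D^2=17$ and $\nu(F)=\frac1{16}<\frac2{17}\le\nu(I)$, a contradiction.

It follows that every nonzero subobject $F$ has $P(F)\le P(I)=k/2-j$. Hence $P_j(F)=P(F)-(k/2-j)r(F)\le0$, which proves $\sigma_j$-semistability. ∎

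Let $\epsilon$ be a nonzero linear form on $H^0(L\otimes I^2)$. By Serre duality it is a map $I^2\to\mathcal O_S(-D)[2]$. Composing with multiplication gives a class in
$$\operatorname{Hom}(I\otimes^{\mathbf L}I,\mathcal O_S(-D)[2])=\operatorname{Ext}^1(I,I^\dagger),$$
and so an extension in $\mathcal A$:
$$0\to I^\dagger\to X_\epsilon\to I\to0.$$
The extension does not split. Indeed, $I\otimes^{\mathbf L}I=I\otimes I$ surjects onto $I^2$ with kernel of finite length, so $H^0(L\otimes I\otimes I)\to H^0(L\otimes I^2)$ is onto.

The dual extension has the transposed class, up to sign. Our class is symmetric, so $X_\epsilon^\dagger\cong X_\epsilon$. The object $X_\epsilon$ has $r=0$, $c_1=D$, $\iota=D^2$ and $P=0$.

**Proposition 3.5.** *If $X_\epsilon$ is not $\sigma$-semistable, then some inclusion $I_W\subset I$ with $|W|<k/2$ lifts to $X_\epsilon$.*

*Proof.* Write $X=X_\epsilon$. By Lemma 3.4, $X$ is $\sigma_j$-semistable of slope zero. In particular it has no nonzero subobject with $\iota=0$, so all its Harder–Narasimhan factors for $\sigma$ have $\iota>0$. Let $F$ be the first factor. Then $P(F)>0\ge P_j(F)$, so $r(F)\ge1$.

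By self-duality and (S3), the last factor is $F^\dagger$. Let $X'$ be the subquotient formed by the remaining factors. Then
$$\iota(X')=D^2-2\iota(F)\ge0,$$
with equality only if $X'=0$.

We claim that $F$ is a sheaf. The subsheaf $\mathcal H^{-1}(F)\subset\mathcal H^{-1}(X)=\mathcal O_S(-D)$ has torsion-free quotient, so it is $0$ or $\mathcal O_S(-D)$. In the second case $\mathcal H^0(F)\in\mathcal T$ would have positive rank and $\iota=\iota(F)-D^2/2\le0$. This is impossible, which proves the claim.

The map $F\to I$ is nonzero, because $I^\dagger$ is semistable of negative slope. If $r(F)=1$, Lemma 3.2 finishes the proof.

It remains to exclude the two cases of Lemma 3.3. Put $G=-c_1(F)$. Since $c_1(F^\dagger)=2D-G$, we have
$$c_1(X')=2G-D.$$

*Case $D^2=18$.* Here $X'=0$, so $D\equiv2G$. This is impossible, as $4\nmid18$.

*Case $D^2=17$.* Here $\iota(F)=8$, $D\cdot G=9$ and $\operatorname{ch}_2(F)=1$. We show that $G$ is nef with $G^2=4$, and that $2G-D$ is effective. This is a contradiction, because then $G\cdot(2G-D)=-1$.

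The quotient $F^{\min}$ has $P>0$. If it had rank one, it would be $I_W(-G')$ with $0<\iota\le4$. That means $\frac92\le D\cdot G'<\frac{17}2$, contradicting Lemma 3.1. So it has rank two, and Lemma 3.3 gives $\iota(F^{\min})=8$. The kernel has $\iota=0$ and so vanishes. Hence $F=F^{\min}$ is slope-stable.

By (S5) we have $G^2\ge4$, while the Hodge index theorem gives $G^2\le81/17$. Thus $G^2=4$, and by (S5) the pullback of $F$ to every smooth curve is semistable.

Write the image of $F\to\mathcal O_S$ as $I_W(-G'')$ with $G''\ge0$. The kernel has rank one and $\iota=D\cdot G''-\frac12$. If $G''\ne0$, the kernel lies in $\mathcal T$. The image is then a quotient in $\mathcal A$, again contradicting Lemma 3.1. So $F\to\mathcal O_S$ is nonzero along every curve. Semistability gives $\deg F\le0$ on every curve, so $G$ is nef.

Finally, $X'$ has $r=0$, $\iota=1$ and $P=0$. It is semistable, since otherwise its first factor would have slope at least $\frac12>\nu(F)$. If $\mathcal H^0(X')$ had positive rank, the quotient $\mathcal H^0(X')^{\min}$ would have $P\ge0$ and $0<\iota\le1$. Then (3.1) would give $1\ge17/4$. So $\mathcal H^0(X')$ is torsion, and the torsion-free sheaf $\mathcal H^{-1}(X')$ has rank zero and vanishes. Thus $X'$ is a torsion sheaf, and $c_1(X')=2G-D$ is effective. ∎

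## 4. Proof of Theorem A

Let $T$ be the normalization of an irreducible curve in $Y$, and let $\gamma:T\to\mathbb P$ be the induced map. Put $h=H\cdot T$, $e=E\cdot T$ and $V=H^0(L)$. Let $p,q$ be the projections of $S\times T$ to $S$ and $T$. We must prove
$$(k-2)e-kh\le0. \tag{4.1}$$

### Curves not contained in $E$

Take $I=\mathcal O_S$. By Serre duality, $I_W\subset\mathcal O_S$ lifts to $X_\epsilon$ exactly when $\epsilon$ annihilates $H^0(L\otimes I_W)$, that is, when $[\epsilon]$ lies in the span of $W$. Under the hypothesis on $T$ in Theorem A, Proposition 3.5 shows that $X_{\gamma(t)}$ is $\sigma$-semistable for general $t$. For $k=3,4$, that hypothesis says only that the curve is not contained in $E$.

Put $\mathcal N=\gamma^*\mathcal O(1)$. The quotient $V\otimes\mathcal O_T\to\mathcal N$ is an element of $H^2(\mathcal O_S(-D))\otimes H^0(\mathcal N)$. It defines a triangle
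$$\mathcal O_S(-D)\boxtimes\mathcal N[1]\to\mathcal E\to\mathcal O_{S\times T}$$
with fibres $\mathcal E_t=X_{\gamma(t)}$. For a sheaf $\mathcal M$ on $T$, put $\Phi(\mathcal M)=Rp_*(\mathcal E\otimes^{\mathbf L}q^*\mathcal M)$. There is a triangle
$$R\Gamma(\mathcal M\otimes\mathcal N)\otimes\mathcal O_S(-D)[1]\to\Phi(\mathcal M)\to R\Gamma(\mathcal M)\otimes\mathcal O_S. \tag{4.2}$$
So $\Phi(\mathcal M)\in\mathcal A$ if $\mathcal M$ is torsion or a line bundle of large degree. Likewise $\Phi(\mathcal M)[1]\in\mathcal A$ if $\mathcal M$ is a line bundle of very negative degree. For every line bundle, $P(\Phi(\mathcal M))=-kh/2$.

Let $R=\gamma^{-1}(S)$, a divisor of degree $e$. Choose a line bundle $\mathcal M$ such that $\mathcal M(-R)$ has large degree. For sufficiently many general points $t_i$ we obtain two exact sequences in $\mathcal A$:
$$0\to\Phi(\mathcal M)\to\bigoplus_i\mathcal E_{t_i}\to\Phi\big(\mathcal M(-\textstyle\sum t_i)\big)[1]\to0,$$
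$$0\to\Phi(\mathcal M(-R))\to\Phi(\mathcal M)\to\Phi(\mathcal O_R)\to0.$$
The first shows that every subobject of $\Phi(\mathcal M)$ has $P\le0$.

Let $\mathcal J$ be the kernel of the surjection $H^0(\mathcal O_R)\otimes\mathcal O_S\to\gamma_*\mathcal O_R$. It lies in $\mathcal T$, and $P(\mathcal J)=(k/2-1)e$. For the sheaf $\mathcal O_R$, the connecting map of (4.2) corresponds under Serre duality to the multiplication map
$$H^0(\mathcal O_R)\otimes V\to H^0(\mathcal N|_R).$$
This map annihilates $H^0(\mathcal J\otimes L)$. Hence $\mathcal J$ lifts to a subobject of $\Phi(\mathcal O_R)$. Its preimage in $\Phi(\mathcal M)$ has
$$P=-kh/2+(k/2-1)e.$$
This is at most $0$, which proves (4.1).

### Curves contained in $E$, for $k=3,4$

Now $\gamma$ maps $T$ to $S$. Let $\mathcal I$ be the ideal of its graph in $S\times T$, and put $\mathcal I^\dagger=R\mathcal Hom(\mathcal I,p^*\mathcal O_S(-D))[1]$. Since $L$ is very ample and has no higher cohomology,
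$$Rq_*(p^*L\otimes\mathcal I^2)=\gamma^*(N^\vee_{S/\mathbb P}\otimes L).$$
The map $T\to E$ gives a line bundle quotient $\mathcal N$ of this bundle, of degree $h-e$.

By duality for $q$, this quotient is a map $\mathcal I^2\to\mathcal O_S(-D)\boxtimes\mathcal N[2]$. Composing with multiplication, as in §3.3, gives a triangle
$$\mathcal I^\dagger\otimes q^*\mathcal N\to\mathcal E\to\mathcal I.$$
Its fibres are extensions $X_\epsilon$ with $I=I_{\gamma(t)}$. As $k\le4$, the only ideal $I_W\subset I$ with $|W|<k/2$ is $I$ itself. The extensions do not split, so all fibres are $\sigma$-semistable by Proposition 3.5.

Let $\vartheta$ be a theta characteristic on $T$, so that $\chi(\vartheta)=0$. For classes of rank zero, Riemann–Roch gives $P=\chi+\frac12L\cdot c_1$. Therefore
$$P\big(Rp_*(\mathcal I\otimes q^*\vartheta)\big)=-P(R\gamma_*\vartheta)=-h/2.$$
Duality for $p$ gives
$$Rp_*(\mathcal I^\dagger\otimes q^*\vartheta)=\big(Rp_*(\mathcal I\otimes q^*\vartheta)\big)^\dagger[-1],$$
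which also has $P=-h/2$. Twisting by $\mathcal N$ adds $(h-e)P(I^\dagger)=-(k/2-1)(h-e)$. By (S4),
$$0\ge P\big(Rp_*(\mathcal E\otimes q^*\vartheta)\big)=-h-(k/2-1)(h-e).$$
This is (4.1).

### Sharpness

For the blow-up of $\mathbb P^N$ along a smooth subvariety $Z$, the Segre class formula is
$$(sH-E)^i\cdot H^{N-i}=s^i-\int_ZH^{N-i}(1+sH)^i\,c(N_{Z/\mathbb P^N})^{-1}. \tag{4.3}$$
Let $(S,D)$ be a polarized abelian surface of Picard number one. Every $(R_k)$ holds vacuously. If $D^2\ge10$, then $D$ embeds $S$ in some $\mathbb P^N$, and $c(N_{S/\mathbb P^N})=(1+H)^{N+1}$.

For type $(1,6)$ we have $D^2=12$, $N=5$, and
$$(3H-E)^5=243-12(90-90+21)=-9.$$
For type $(1,7)$ we have $D^2=14$, $N=6$, and
$$(2H-E)^5\cdot H=32-14(10-7)=-10.$$
So these two divisors are not nef. This completes the proof of Theorem A. ∎

**Remark 4.1.** In [BFPS] the inequality $D\cdot G\ge G^2+4$ is stated only for $G^2=-1,0$. It is also needed for $G^2=-2$. Take a ruled surface over an elliptic curve, with fibre $F$ and a section $G$ of square $-2$, and put $D=4G+9F$. Then $D^2=40$ and the hypotheses as stated there hold. But $L$ embeds $G$ as a plane cubic, and $2H-E$ is negative on the strict transform of a general line in its plane. So $(R_4)$ is the correct form of that hypothesis.

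## 5. Proof of Theorem B(2)

We return to $S=C\times B$ and $D=5A$ from §2. Here $D^2=50\ell$ and $(R_5)$ holds, so Theorem A applies with $k=4$ and with $k=5$. In particular $2H-E$ is nef.

Let $Y^\circ=\mathbb P\setminus\operatorname{Sec}(S)$, viewed as an open subset of $Y$. By the case $k=5$, the divisor $5H-3E$ is nonnegative on every curve meeting $Y^\circ$. A divisor that is nonnegative on all covering families of curves is pseudoeffective [BDPP]. The identity
$$3(2H-E)=H+(5H-3E)$$
now shows that $2H-E$ is big, and that it is positive on every curve meeting $Y^\circ$.

Suppose its section ring is generated in degree one. A nef and big divisor with finitely generated section ring is semiample [La, Theorem 2.3.15]. So the quadrics containing $S$ define a morphism $\Psi$ from $Y$ onto the Proj of the section ring. The image is normal and the fibres are connected. No curve meeting $Y^\circ$ is contracted. By Zariski's main theorem, $\Psi$ maps $Y^\circ$ isomorphically onto an open subset of the image, and $\Psi^{-1}(\Psi(Y^\circ))=Y^\circ$.

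Choose $b\in B$ at which the map $\mathcal Q\to\mathcal O_B(-o)$ of Proposition 2.1 is surjective. The bundle
$$L-C_b=K_S+4A+(A-C_b)$$
is very ample by Reider's theorem and has $H^1=0$ by Kodaira vanishing. So the span $\Lambda$ of $C_b$ is a $\mathbb P^5$, and $\Lambda\cap S=C_b$ as schemes.

Very ampleness also shows that the line spanned by a length two subscheme of $S\setminus C_b$ misses $\Lambda$. A secant line through a point of $C_b$ either lies in $\Lambda$ or meets $\Lambda$ only at that point. Hence
$$\Lambda^\circ:=\Lambda\cap Y^\circ=\Lambda\setminus\operatorname{Sec}(C_b).$$
The removed set has codimension two, so $\operatorname{Pic}(\Lambda^\circ)\cong\mathbb Z$, generated by $\mathcal O(1)$.

The strict transform of $\Lambda$ is $\operatorname{Bl}_{C_b}\Lambda$, and $\Psi$ maps it birationally onto a fivefold $Z$. The normal bundle of $C_b\subset\Lambda$ has degree $6\cdot7+2=44$. By (4.3),
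$$\deg Z=32-(70-44)=6.$$
Restriction of quadrics containing $S$ to $\Lambda$ factors through $H^0(B,\mathcal Q)\to\mathcal Q|_b$. Every global section of $\mathcal Q$ lies in the kernel of $\mathcal Q\to\mathcal O_B(-o)$. So the restricted quadrics span a space of dimension at most $7$. Thus $Z$ is a sextic hypersurface in $\mathbb P^6$, and $\omega_Z=\mathcal O_Z(-1)$.

But $\Psi$ identifies $\Lambda^\circ$ with an open subset of $Z$, on which $\mathcal O_Z(1)$ restricts to $\mathcal O(2)$. Comparing canonical bundles gives $\mathcal O(-6)\cong\mathcal O(-2)$ on $\Lambda^\circ$, a contradiction. ∎
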